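\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{{\rm i}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{ass}{Assumption}
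\newtheorem{exam}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant analytic sets of a typical equilibrium]{All the invariant analytic sets of a typical Hamiltonian equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the germs of invariant analytic sets, of any dimension and with any singularities, at an equilibrium of a typical analytic Hamiltonian with $n$ prescribed real non-resonant frequencies. The Birkhoff normal form exhibits a continuum of irreducible formal invariant sets. We prove that at most $3^n+n+3$ of them converge: those given by the theorems of Dulac--Stolovitch, Lyapunov and Bruno, the zero energy level and the whole space. No arithmetic condition is needed, and typical refers both to Baire category and to measure. In infinite dimension, we find all the real analytic invariant submanifolds through the origin for the nonlinear Schr\"odinger equation on a torus, with a non-resonant convolution potential and a typical nonlinearity.
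\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The aim of this paper is to decide which of the invariant sets displayed by a formal normal form really exist. Our starting point is the work of Massetti, Procesi and Stolovitch \cite{MPS25}. They show that, under a Diophantine condition and further hypotheses, the zero set $\Sigma$ of the resonant monomials survives as an analytic invariant set of a holomorphic vector field, even in infinite dimension. They also point out that for a real elliptic system, such as the Schr\"odinger equation, $\Sigma$ has no real point besides the origin. One would therefore like to know whether any other part of the normal form survives. To our knowledge this was open already in finite dimension, so we begin there.

\medskip
\textit{The finite dimensional case.} Let $n\ge2$, let $\omega\in\R^n$ have rationally independent entries, and consider a holomorphic Hamiltonian
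\begin{equation}\label{ham}
H=\omega\cdot I+P(x,y),\qquad I_j=x_jy_j,\qquad P=O(|x|^3+|y|^3),
\end{equation}
near the origin of $\C^{2n}$. This covers the real elliptic equilibria ($y=\bar x$) and the real saddles ($x,y$ real). In suitable formal symplectic coordinates $H$ becomes its Birkhoff normal form $h(I)$, and the equations of motion read
\begin{equation}\label{bnf}
\dot x_j=\Omega_j(I)x_j,\qquad \dot y_j=-\Omega_j(I)y_j,\qquad \Omega=\nabla h .
\end{equation}
Thus every formal subvariety $Z$ of the space of actions gives a formal invariant set $\{I\in Z\}$, which can be cut further by coordinate hyperplanes. Apart from $\{H=0\}$ and $\C^{2n}$, three kinds of such sets are known to be analytic.
\begin{itemize}[leftmargin=*]
\item If $\omega$ is Diophantine, a convergent change of variables makes the vector field linear on $\Sigma=\{I=0\}$. This is Stolovitch's version of a theorem of Dulac \cite{Sto94,MPS25}. It gives $3^n$ invariant manifolds, the coordinate subspaces contained in $\Sigma$.
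\item The $n$ coordinate planes $(x_j,y_j)$ are always analytic, by Lyapunov's theorem \cite{SM71,Gio12}.
\item If $\omega$ is Diophantine, the set where $\Omega(I)$ is proportional to $\omega$ is analytic, by a theorem of Bruno \cite[Part II]{Bru89}, \cite{Bru20}; see also \cite{EFK13,MP26}. In general it has dimension $n+1$. We call it the \emph{Bruno cone}.
\end{itemize}
Our main result, Theorem \ref{main}, is the converse of these three theorems:

\medskip
\noindent\textit{Fix any rationally independent $\omega\in\R^n$. For a typical $P$, every irreducible germ of invariant analytic set at the origin is one of the $3^n+n+3$ sets just mentioned.}
\medskip

Questions of this kind go back to Poincar\'e's theorem on first integrals \cite{Poi92}. Fermi \cite{Fer23} extended it to invariant hypersurfaces. Benettin, Ferrari, Galgani and Giorgilli \cite{BFGG82} extended it to manifolds of intermediate dimension, and the families of tori with proportional frequencies appear among their exceptions. These results concern manifolds depending regularly on a perturbation parameter, and give no information on a single Hamiltonian. For a single Hamiltonian with given quadratic part, Siegel \cite{Sie41,Sie54} proved generic non-integrability and divergence of the normalization. P\'erez-Marco \cite{PM03} proved that the normal form, the normalization and each given formal first integral are either always convergent or generically divergent. Krikorian \cite{Kri22} and Fayad \cite{Fay23} established the generic divergence of the normal form itself.

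Our problem differs from these in that there is no given series to be tested. There is a continuum of varieties $Z$, and the convergent one could depend on $H$ in an arbitrary way. It could also be singular, and it need not contain real points or periodic orbits.

We proceed as follows. Suppose that the frequency ratios are not constant on an invariant germ. At distance $\rho$ from the origin, a piece of the germ is then a graph over a family of tori, and the family crosses many resonances of order $K=\rho^{-b}$. As in Poincar\'e's argument, each resonance imposes conditions on the perturbation. The graph has free parameters with which it could try to meet them, but we show that there are far more conditions than parameters. Comparing the two, in the spirit of the entropy estimates of Kolmogorov and Tikhomirov \cite{KT59}, we find that most perturbations of size $e^{-K/\rho}$ have no such graph at all. The sets with constant frequency ratios are finite in number, and we treat them by a variant of Siegel's method.

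\medskip
\textit{The infinite dimensional case.} We consider the model of \cite[Example 2]{MPS25} on its real phase space, on a torus of any dimension and with an analytic nonlinearity:
\begin{equation}\label{nls}
\im u_t=-\Delta u+\mathtt V\star u+f(|u|^2)u,\qquad \vartheta\in\T^{\mathtt d}.
\end{equation}
In Theorem \ref{main-nls} we prove that, for every non-resonant $\mathtt V$ and typical $f$, the only real analytic invariant submanifolds through the origin are those forced by the gauge and translation symmetries. Hence the manifolds of \cite{MPS25} have no real counterpart in general. In contrast with Theorem \ref{main}, singular sets are not treated here. Our explicit hypothesis on $f$ also excludes pure powers.

\section{Analytic Hamiltonians, normal forms and invariant ideals}

\subsection{Functional setting}
The vector $\omega$ is fixed from now on. We write $z=(x,y)$ and, for a power series $g=\sum g_\alpha z^\alpha$,
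\[
\|g\|=\sum_\alpha|g_\alpha|,\qquad X_g=\sum_j\Big(\frac{\partial g}{\partial y_j}\frac{\partial}{\partial x_j}-\frac{\partial g}{\partial x_j}\frac{\partial}{\partial y_j}\Big).
\]
Let $\cH_\C$ be the space of series of finite norm with a zero of order at least three. Let $\cH_{\rm hyp}$ and $\cH_{\rm ell}$ be the subspaces of series which are real on $\R^{2n}$ and on $\{y=\bar x\}$ respectively. We denote by $\cH$ any one of these three real Banach spaces. For $P\in\cH$, the letter $H$ always stands for \eqref{ham}.

Each $\cH$ has a natural real basis $(\mathbf e_\iota)$ of homogeneous polynomials. It consists of $z^\alpha,\im z^\alpha$ for $\cH_\C$, of $z^\alpha$ for $\cH_{\rm hyp}$, and of $I^\alpha$, $x^\alpha y^\beta+x^\beta y^\alpha$, $\im(x^\alpha y^\beta-x^\beta y^\alpha)$ for $\cH_{\rm ell}$, with each pair $\alpha\neq\beta$ taken once.

\begin{defn}[Negligible sets]
A \emph{cube measure} on $\cH$ is the law of $P_0+R\sum_\iota 2^{-\deg \mathbf e_\iota}\varsigma_\iota\mathbf e_\iota$, where $P_0\in\cH$, $R>0$ and the $\varsigma_\iota$ are independent and uniform in $[-1,1]$. A set is \emph{negligible} if it is contained in a countable union of closed sets, each of which is null for every cube measure.
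\end{defn}
Every ball carries a cube measure, so a negligible set is also meagre.

\subsection{Structure of invariant ideals}
We normalize $H$ formally by composing time one flows of homogeneous Hamiltonians without resonant terms. The coefficients of $h$ and of the \emph{Birkhoff coordinates} are then polynomials in those of $P$. The construction commutes with dilations and with the torus action $(x_j,y_j)\mapsto(e^{\im\theta_j}x_j,e^{-\im\theta_j}y_j)$.

A germ of analytic set $V$ at $0\in\C^{2n}$ is \emph{invariant} if its ideal $\fp\subset\C\{z\}$ satisfies $X_H\fp\subset\fp$. Equivalently, $X_H$ is tangent to $V$ at its regular points. The irreducible components of $V$ are then invariant too. We set $\hat\fp=\fp\,\C[[z]]$. We shall use the following standard facts \cite{Art68,dJP00,Rui93}. An \emph{arc} is a vector of series in $s\,\C[[s]]$.
\begin{enumerate}[(F1),leftmargin=*]
\item $\hat\fp\cap\C\{z\}=\fp$. If $\fp$ is prime, then $\hat\fp$ is prime of the same height.
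\item A prime ideal $\fz$ of a ring of formal series over $\C$ has height $c$ if and only if there are $f_1,\dots,f_c\in\fz$ and $\Delta_0\notin\fz$ such that $\Delta_0\fz\subset(f_1,\dots,f_c)$ and the $df_i$ are linearly independent modulo $\fz$.
\item If $\fz$ is such a prime and $\Delta\notin\fz$, some arc annihilates $\fz$ but not $\Delta$.
\item (Artin) An arc annihilating $\fp$ agrees up to any given order with a convergent arc lying in $V$.
\item (Grauert--Hironaka) Fix a local monomial order refining the degree. Every series is congruent modulo $\hat\fp$ to a unique series containing no leading monomial of $\hat\fp$. The remainder of a convergent series converges.
\end{enumerate}

\begin{lemma}\label{ideal}
Let $V$ be irreducible and invariant. In Birkhoff coordinates, $\hat\fp$ is generated by the coordinates which it contains and by the prime ideal $\fz:=\hat\fp\cap\C[[I]]$.
\end{lemma}
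\begin{proof}
On jets of a given order, $X_h$ is the sum of the diagonal operator $X_{\omega\cdot I}$ and of a nilpotent operator commuting with it. Hence the spectral projections of $X_{\omega\cdot I}$ are polynomials in $X_h$. The eigenfunctions are the series $x^{k^+}y^{k^-}f(I)$, where $k^\pm$ are the positive and negative parts of $k\in\Z^n$, and the eigenvalues $k\cdot\omega$ are distinct. Ideals of $\C[[z]]$ are closed, so all such components of an element of $\hat\fp$ lie in $\hat\fp$. The claim follows because $\hat\fp$ is prime.
\end{proof}

With $V$ we associate the sets of indices
\[
S=\{j:\ I_j\notin\fz\}\ \subset\ T=\{j:\ x_j\notin\hat\fp\ \text{ or }\ y_j\notin\hat\fp\}.
\]

\begin{defn}
We call $V$ \emph{twisting} if $\omega_i\Omega_j-\omega_j\Omega_i\notin\fz$ for some $i,j\in T$.
\end{defn}

\subsection{Nondegeneracy}
Write $\Omega=\omega+BI+O(|I|^2)$. We call $P$ \emph{nondegenerate} if all square submatrices of the $n\times(n+1)$ matrix $(B\,|\,\omega)$ are invertible and $\omega\cdot B^{-1}\omega\ne0$. An example is $P=\frac12BI\cdot I$ with $B_{ij}=\omega_i\omega_j\,ij/(i+j)$: here $B$ is positive definite, and $(B\,|\,\omega)$ is a Cauchy matrix with rescaled rows and columns. So the degenerate $P$ lie in the zero set of a non-zero polynomial in finitely many coordinates, and form a negligible set.

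For $\emptyset\ne S\subset\{1,\dots,n\}$ we define, in Birkhoff coordinates, the formal set
\[
\cB_S=\{x_l=y_l=0\ \text{ for } l\notin S,\quad \Omega_i/\omega_i=\Omega_j/\omega_j\ \text{ for } i,j\in S\}.
\]
The $\cB_{\{j\}}$ are the Lyapunov planes and $\cB_{\{1,\dots,n\}}$ is the Bruno cone.

\begin{lemma}\label{nontwist}
Let $P$ be nondegenerate, and let $V$ be irreducible, invariant and not twisting. Then $\hat\fp$ defines either a coordinate subspace contained in $\Sigma=\{I=0\}$ or one of the sets $\cB_S$.
\end{lemma}
\begin{proof}
If $S=\emptyset$ this is Lemma \ref{ideal}. Otherwise, the equations $I_l=0$ for $l\notin S$ and $\Omega_j=(1+a)\omega_j$ for $j\in S$ define a smooth formal curve $I_S=aB_S^{-1}\omega_S+O(a^2)$. Here $B_S$ is the principal submatrix indexed by $S$. The prime $\fz$ is not maximal and contains the ideal of this curve, so the two coincide. For $l\notin S$, nondegeneracy implies that $\Omega_l-(1+a)\omega_l$ has a simple zero along the curve. Since $V$ is not twisting, $T=S$.
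\end{proof}

\section{Main results and examples}

\begin{Thm}\label{main}
Let $n\ge2$, let $\omega\in\R^n$ be rationally independent, and let $\cH$ be $\cH_\C$, $\cH_{\rm hyp}$ or $\cH_{\rm ell}$. For all $P\in\cH$ outside a negligible set, $P$ is nondegenerate and every irreducible germ at $0$ of complex analytic set invariant for $X_H$ is, in Birkhoff coordinates, one of the following:
\begin{enumerate}[(i)]
\item one of the $3^n$ coordinate subspaces contained in $\Sigma$;
\item one of the $n$ Lyapunov planes;
\item the Bruno cone;
\item the hypersurface $\{H=0\}$, or $\C^{2n}$.
\end{enumerate}
In particular, there are at most $3^n+n+3$ such germs.
\end{Thm}

\begin{remark}
If $\omega$ is Diophantine, all the sets in the list are analytic by the results quoted in the Introduction, so the bound is attained. These existence results are not used in our proofs.
\end{remark}

We now turn to \eqref{nls}. Let $\mathtt V$ have bounded real Fourier multipliers $\mathtt V_j$, and set $\omega_j=|j|^2+\mathtt V_j$ for $j\in\Z^{\mathtt d}$. Let $f(I)=\sum_{i\ge1}f_iI^i$ with $(f_i)\in\ell^1(\R)$. Negligible sets of nonlinearities are defined as above, using the basis $(I^i)$. The phase space is the Banach algebra with norm
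\[
\Big(\sum_j\langle j\rangle^{2\sigma}e^{2\mathtt s\sqrt{\langle j\rangle}}|u_j|^2\Big)^{1/2},\qquad \langle j\rangle=\max(|j|,1),\quad\sigma>\mathtt d/2,\quad \mathtt s\ge0 .
\]
For $S\subset\Z^{\mathtt d}$, let $E_S$ be the subspace of functions with Fourier support in $S$. A submanifold through $0$, of finite or infinite dimension, is called invariant if the solutions starting on it stay on it as long as they remain in some fixed neighborhood of $0$.

\begin{ass}\label{ass}
The $\omega_j$ are rationally independent. For all $I\in(0,1)$ and $r\ge2$, the $r$ numbers $a_i=I^if^{(i)}(I)$, $1\le i\le r$, have transcendence degree at least $r-1$ over the field $\Q(\omega)$ generated by the $\omega_j$.
\end{ass}

\begin{Thm}\label{main-nls}
If the $\omega_j$ are rationally independent, Assumption \ref{ass} holds for all $f$ outside a negligible set. Under this assumption, the germs at $0$ of real analytic invariant submanifolds of \eqref{nls} are exactly the following:
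\begin{enumerate}[(i)]
\item the subspaces $E_S$, where $S$ is empty or a coset of a subgroup of $\Z^{\mathtt d}$;
\item for each affinely independent $S\subset\Z^{\mathtt d}$, one manifold tangent to $E_S$. On it, every solution moves by gauge transformations and translations.
\end{enumerate}
\end{Thm}

\subsection{Examples and applications}
In the first three examples $P$ is as in Theorem \ref{main}.

\begin{exam}[Invariant manifolds with several modes]
Let $P\in\cH_{\rm ell}$. The complexification of a real analytic invariant submanifold through $0$ is smooth, invariant and stable under conjugation. The Bruno cone and $\{H=0\}$ are singular, and no non-zero subspace of $\Sigma$ is stable under conjugation. Hence the $n$ Lyapunov discs are the only such submanifolds of dimension between $1$ and $2n-1$.
\end{exam}

\begin{exam}[Sets of uniqueness]
Let $P\in\cH_{\rm ell}$, and let $A_i$ be compact invariant sets shrinking to the origin, for instance KAM tori or periodic orbits. Suppose that no $A_i$ lies in the union of the finitely many proper invariant germs. Then an analytic germ which vanishes on $A_i$ for all large $i$ is identically zero. Indeed, such germs form a radical ideal preserved by $X_H$. Its zero set is invariant and contains $A_i$ for large $i$, so it is $\C^{2n}$.
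\end{exam}

\begin{exam}[Meromorphic first integrals]
Let $F=F_1/F_2$ be a first integral, with $F_1,F_2$ coprime. If both vanished at $0$, the invariant hypersurfaces $\{F_1=aF_2\}$ would have infinitely many different components. So $F$ or $1/F$ is holomorphic. For holomorphic $F$, apply this to $(F-F(0))/H$. Since $H$ is irreducible, it divides $F-F(0)$. Iterating, we see that every meromorphic first integral is a function of $H$.
\end{exam}

\begin{exam}[NLS on the circle]
For $\mathtt d=1$, Theorem \ref{main-nls} leaves the plane waves, the four dimensional manifolds of travelling waves, and the spaces of functions $e^{\im j\vartheta}U(q\vartheta)$. In particular there is no analytic invariant manifold through the origin of finite dimension larger than four.
\end{exam}

\section{Proof of the main results}

By Lemma \ref{nontwist} and (F1), Theorem \ref{main} follows from the next two statements.

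\begin{prop}\label{twist}
The set of $P\in\cH$ admitting a twisting germ other than $\{H=0\}$ and $\C^{2n}$ is negligible.
\end{prop}

\begin{prop}\label{cones}
If $2\le|S|\le n-1$, the set of nondegenerate $P\in\cH$ for which $\cB_S$ is analytic is negligible.
\end{prop}

\subsection{Adapted charts and the homological equation}\label{sec:charts}
A \emph{type} is a quadruple of integers $(d,m,p,b)$ with
\[
2\le d\le n,\qquad m,p\ge1,\qquad c:=2n-d-m\ge1,\qquad b\ge5pn^2 .
\]
Given a type, an integer $M$ and a small $\rho$ with $1/\rho\in\N$, we set
\[
K=\rho^{-b},\qquad \eps=K^{-M},\qquad \eta=e^{-K/\rho},\qquad Q=5K/\rho .
\]
The integer $M$ will be fixed in Lemma \ref{step} in terms of the type. In this subsection and the next, $C$ denotes constants which depend on $\omega$ and on the type, but \emph{not on $M$ or $\rho$}. We always take $\rho$ small in terms of $\omega$, the type and $M$. In particular $\eta$ is smaller than any given power of $\eps$.

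We use variables $\xi=(\zeta,w)\in\C^m\times(\C^*)^d$ and $v\in\C^c$, with maximum norms. Let
\[
U_a=\{|\zeta|\le a,\ 1/a\le|w_j|\le a\},\qquad U=U_1 .
\]
For a function $u(\xi)$ we put $|u|_0=\sup_U|u|$ and $|u|_1=|u|_0+|Du|_0$.

\begin{defn}[Charts]
Let $\ell=\lfloor\log(1/\rho)\rfloor$. A \emph{chart} is a map $\Xi\in\C[\zeta,w^{\pm1},v]^{2n}$ with the following properties. Its exponents have modulus at most $\ell$. Its coefficients belong to $\rho^\ell\Z[\im]$ and have modulus at most $1$. On $U_2\times\{|v|\le1\}$ one has $|\Xi|\le\frac12$, the matrix $D\Xi$ is invertible, and $|\Xi^*X_g|\le K\|g\|$ for all $g$.

We denote by $\cG(\Xi)$ the set of $P\in\cH$ such that $\Xi^*X_H$ is tangent to a graph $v=\phi(\xi)$, with $\phi$ holomorphic and bounded by $\eps$ in the interior of $U_2$.
\end{defn}
There are at most $e^{1/\rho}$ charts, and $\cG(\Xi)$ is closed by Montel's theorem. We set $C_0=2\max_j\max(|\omega_j|,|\omega_j|^{-1})$.

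\begin{defn}[Adapted charts]\label{adapted}
A chart $\Xi$ is \emph{adapted} to $P$ if $\|H\|\le K$ and there are $\mu\in\R$ and polynomials $\lambda_1,\dots,\lambda_d,\Lambda_1,\dots,\Lambda_c$ in $\zeta$ satisfying (A1)--(A3) below. Here $\delta_{k,a}=k\cdot\lambda-\Lambda_a$, and $\cR$ is the set of $k\in\Z^d$ with
\[
|k_1+\mu k_2|\le K\rho^{2p},\qquad K\rho^{2p(j-2)}\le k_j\le 2K\rho^{2p(j-2)}\quad(2\le j\le d).
\]
\begin{enumerate}[({A}1),leftmargin=*]
\item $\lambda_2=(\mu+\rho^p\zeta_1)\lambda_1$, and $|\lambda_j|,|\Lambda_a|,|\lambda_1|^{-1}\le C_0$ for $|\zeta|\le1/\rho$.
\item With $Y=\Xi^*X_H$, the functions $Y^\zeta$, $Y^{w_j}-\lambda_jw_j$ and $\partial_vY^v-{\rm diag}(\Lambda_a)$ are bounded by $\eps$ on $U\times\{0\}$.
\item For each $k\in\cR$ there is a polynomial $\theta_k(\zeta)$ such that $|\theta_k|\ge1$ at the zeros of $\delta_{k,1}$ in $\{|\zeta|\le1\}$. For each $k\in\cR$ and $\beta\in\{0\}\times\{0,\dots,K\}^{m-1}$ there is a polynomial $g_{k\beta}\in\cH_\C$, of degree at most $K/\sqrt\rho$ and norm at most $\eta^{-1/10}$, such that $W=\Xi^*X_{g_{k\beta}}$ satisfies
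\[
|W|\le K^2\ \text{ on } U\times\{|v|\le\tfrac12\},\qquad |W^{v_1}-\theta_k\,\zeta^\beta w^k|\le\eps\ \text{ on } U\times\{0\}.
\]
\end{enumerate}
\end{defn}
Thus $Y$ is nearly integrable along $v=0$, one frequency ratio varies with $\zeta_1$, and the resonant harmonics can be excited by polynomial perturbations. The next two results are proved in the Appendix.

\begin{prop}\label{exist}
Let $P$ admit a twisting germ other than $\{H=0\}$ and $\C^{2n}$. There is a type such that, for every $M$ and every sufficiently small $\rho$ (depending also on $P$ and on the germ), some chart $\Xi$ is adapted to $P$ and satisfies $P\in\cG(\Xi)$.
\end{prop}

Given an adapted chart, we define the homological operator on $\C^c$-valued functions by
\[
(L_0u)_a=\sum_j\lambda_jw_j\partial_{w_j}u_a-\Lambda_au_a=\sum_k\delta_{k,a}(\zeta)\,u_{k,a}(\zeta)\,w^k ,
\]
where $u_a=\sum_ku_{k,a}(\zeta)w^k$. Let $\cE\subset\C[\zeta,w^{\pm1}]^c$ be the space of those $u$ whose exponents all have modulus at most $Q$. We call the mode $(k,a)$ \emph{good} if $\sup_{|\zeta|\le1}|\delta_{k,a}|\ge1$, and \emph{bad} otherwise. Accordingly $\cE=\cE_{\rm g}\oplus\cE_{\rm b}$. Let $r=\#\cR\,(K+1)^{m-1}$ be the number of the polynomials $g_{k\beta}$.

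\begin{lemma}[Homological equation]\label{homo}
The following hold.
\begin{enumerate}[(i)]
\item $|u|_1\le K^C|L_0u|_0$ for all $u\in\cE_{\rm g}$.
\item For $k\in\cR$ and $|\zeta_2|,\dots,|\zeta_m|\le1$, there is $|\zeta_1|\le1$ with $\delta_{k,1}(\zeta)=0$.
\item $r\ge100\,(1+\dim_\C\cE_{\rm b})$.
\end{enumerate}
\end{lemma}

\subsection{The counting argument}
Let $\cU$ be the unit ball in the space of polynomials of $\cH$ of degree at most $K/\sqrt\rho$. This space has real dimension $n_0\le K^C$. Let $\upsilon$ be the normalized Lebesgue measure on $\eta\,\cU$.

\begin{lemma}[Main step]\label{step}
For every type there is $M$ such that the following holds for small $\rho$. If $\Xi$ is adapted to $P_0\in\cH$, and $P_1\in\cH$ satisfies $\|P_1-P_0\|\le2\eta$, then
\[
\upsilon\{g:\ P_1+g\in\cG(\Xi)\}\le\eta .
\]
\end{lemma}

\begin{proof}
We use the data of Definition \ref{adapted} for $P_0$. For every $P\in P_1+\eta\,\cU$, the field $\Xi^*X_H$ is bounded by $2K^2$ and satisfies (A2) with $2\eps$ in place of $\eps$. For each such $P$ in $\cG(\Xi)$, choose an invariant graph $\phi_P$. Divide $\C$ into squares of side $\eta^3$. We put two of these $P$ in the same \emph{cell} if the Laurent coefficients of their graphs along $\cE_{\rm b}$ fall in the same squares. There are at most $\eta^{-7\dim\cE_{\rm b}}$ cells. By Lemma \ref{homo}(iii), it suffices to show that the closure of each cell has measure at most $3\eta^{r/4}$.

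Fix a cell and an element $P$ of it. Write $\phi=\phi_P$ and $Y=\Xi^*X_H$. The invariance equation is $D\phi\,Y^\xi=Y^v$. Its linearization involves the complex linear operators
\[
Lu=Du\,Y^\xi+(D\phi\,\partial_vY^\xi-\partial_vY^v)u,\qquad Gg=W^v-D\phi\,W^\xi,\quad W=\Xi^*X_g ,
\]
where all the fields are evaluated at $(\xi,\phi(\xi))$. Cauchy estimates give $|\phi|_1\le C\eps$ and, with (A2), $|(L-L_0)u|_0\le\eps K^C|u|_1$. Hence for $M$ large Lemma \ref{homo}(i) yields
\begin{equation}\label{Lbound}
|u|_1\le K^C|Lu|_0,\qquad |(L-L_0)u|_0\le\eps K^C|Lu|_0\qquad(u\in\cE_{\rm g}).
\end{equation}
We measure the obstruction to solving $Lu=Gg$ by the seminorm
\[
[g]:=\inf_{u\in\cE_{\rm g}}|Gg-Lu|_0,\qquad g\in\cH_\C .
\]

\emph{Step 1: if $P+g$ is in the cell, then $[g]\le\eta^{3/2}$.} Let $u=\phi_{P+g}-\phi$. Then $|u|_1\le C\eps$ and $\|g\|\le2\eta$. Subtracting the two invariance equations and using Taylor's formula, we get
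\begin{equation}\label{taylor}
|Lu-Gg|_0\le K^C(|u|_1+\|g\|)\,|u|_1 .
\end{equation}
Let $u_{\rm g}$ be the part of $u$ in $\cE_{\rm g}$. The coefficients of $u$ along $\cE_{\rm b}$ are at most $2\eta^3$. Since $u$ is bounded on $U_2$, the terms outside $\cE$ contribute at most $CQ2^{-Q}\le\eta^3$ to $|u|_1$. Therefore $|u-u_{\rm g}|_1\le\eta^2$. Now \eqref{Lbound} and \eqref{taylor} give $|u|_1\le K^C(\eta+\eps|u|_1)$. So $|u|_1\le K^C\eta$ if $M$ is large. Using \eqref{taylor} again, $|Lu_{\rm g}-Gg|_0\le K^C\eta^2\le\eta^{3/2}$.

\emph{Step 2: the $g_{k\beta}$ span a complex space of dimension $r$ on which $[g]\ge\eta^{1/8}\|g\|$.} Let $g=\sum a_{k\beta}g_{k\beta}$ with $\max|a_{k\beta}|=1$. As $\|g\|\le r\eta^{-1/10}$ and $r\le K^C$, it is enough to prove that $[g]\ge\eps$. Suppose that $|Gg-Lu|_0\le\eps$ for some $u\in\cE_{\rm g}$. By (A3) and Cauchy estimates in $v$,
\[
|Gg|_0\le K^C,\qquad \Big|(Gg)_1-\sum a_{k\beta}\,\theta_k\,\zeta^\beta w^k\Big|_0\le\eps K^C .
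\]
By \eqref{Lbound}, $|L_0u-Gg|_0\le\eps K^C$. Taking the $k$-th Fourier coefficient of the first component, we obtain
\[
\Big|\delta_{k,1}(\zeta)\,u_{k,1}(\zeta)-\theta_k(\zeta)\sum_\beta a_{k\beta}\zeta^\beta\Big|\le\eps K^C\qquad(k\in\cR,\ |\zeta|\le1).
\]
Evaluate this at the zeros given by Lemma \ref{homo}(ii). The sum over $\beta$ does not depend on $\zeta_1$, so it is bounded by $\eps K^C$ on the whole unit polydisc. Hence $|a_{k\beta}|\le\eps K^C$ for all $k,\beta$. This is a contradiction for $M$ large. We now fix $M$.

\emph{Step 3: packing.} Let $g_1,\dots,g_{\mathtt n}$ be a maximal family in $(\eta/n_0)\,\cU$ with $[g_i-g_j]\ge3\eta^{3/2}$ for $i\neq j$. Every polynomial of $\cH_\C$ of degree at most $K/\sqrt\rho$ and norm at most $1$ lies in $\cU+\im\,\cU$. So, in the space of Step 2, each $g$ with $\|g\|\le\eta/n_0$ satisfies $[g-g_i-\im g_j]\le6\eta^{3/2}$ for some $i,j$. The ball of radius $\eta/n_0$ of that space is thus covered by $\mathtt n^2$ sets of diameter at most $12\eta^{3/2-1/8}$. Comparing volumes in real dimension $2r$, we find
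\[
\mathtt n\ge\big(\eta^{-3/8}/(12n_0)\big)^{r}\ge\eta^{-r/4}.
\]
By Step 1, the translates of the closure of the cell by the $g_i$ are pairwise disjoint. They all lie in $P_1+(1+1/n_0)\eta\,\cU$, whose volume is less than three times that of $\eta\,\cU$. So each of them has relative volume at most $3/\mathtt n\le3\eta^{r/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twist}]
Fix a type, and $M$ as in Lemma \ref{step}. Let $\cF_\rho$ be the union, over all charts $\Xi$, of the closed sets
\[
\cG(\Xi)\cap\overline{\{P:\ \Xi\text{ is adapted to }P\}} .
\]
By Lemma \ref{step}, $\upsilon\{g:P_1+g\in\cF_\rho\}\le e^{1/\rho}\eta$ for every $P_1\in\cH$. Let $\mathbb P$ be a cube measure of size $R$. A translation by $g\in\eta\,\cU$ moves $n_0$ coordinates, each by at most $\eta$. It therefore changes the measure of any set by at most $n_0\eta\,2^{K/\sqrt\rho}/R$. By Fubini's theorem,
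\[
\mathbb P(\cF_\rho)\le \big(e^{1/\rho}+n_02^{K/\sqrt\rho}/R\big)\,e^{-K/\rho}\longrightarrow0\qquad(\rho\to0).
\]
So each closed set $\bigcap_{\rho\le\rho_1}\cF_\rho$ is null for all cube measures. There are countably many types and values of $\rho_1$. By Proposition \ref{exist}, the corresponding sets cover the set in the statement.
\end{proof}

\subsection{Divergence of the intermediate cones}
Here we deal with one formal object. As in \cite{Sie41,PM03}, we use its polynomial dependence on the Taylor coefficients of $P$.

\begin{proof}[Proof of Proposition \ref{cones}]
Assume that $1\in S$ and fix $l\notin S$. We work on the open set of those $P$ for which $B_S$ is invertible and $(B_S^{-1}\omega_S)_1\ne0$. It contains the nondegenerate ones. Marking Birkhoff coordinates with a hat, the ideal of $\cB_S$ has generators
\begin{equation}\label{gens}
\hat x_j,\ \hat y_j\quad(j\notin S),\qquad \hat I_j-\gamma_j(\hat I_1)\quad(j\in S\setminus\{1\}).
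\end{equation}
For a suitable order, their leading monomials are $x_j,y_j$ and $I_j$ respectively. These are pairwise coprime, so \eqref{gens} is a standard basis. The remainder of the original coordinate $x_l$ thus has the form
\[
\psi=\sum_{k\in\Z^S,\ i\ge0}\psi_{k,i}(P)\,w^kI_1^i,\qquad w^k:=x^{k^+}y^{k^-}.
\]
If $\cB_S$ is analytic, $\psi$ converges by (F5).

Let $|k|=\sum|k_j|>2i+5$ and $\delta=k\cdot\omega-\omega_l$. Let $g_k=y_lw^k$, to which we add $x_lw^{-k}$ if $\cH=\cH_{\rm ell}$. We claim that
\begin{equation}\label{affine}
\psi_{k,i}(P+tI_1I_l+\tau g_k)=F_0(t)+\tau F_1(t),
\end{equation}
where $F_1$ is a polynomial of degree $i$ with leading coefficient $\delta^{-i-1}$.

The matrix $B_S$ does not depend on $(t,\tau)$, so the left hand side is a polynomial. By homogeneity, each factor $\tau$ raises the degree in $z$ by at least $|k|-1$ in the Birkhoff coordinates and in $h$, with respect to their lowest order terms. Since $\Omega-\omega$ starts in degree two, each factor $\tau$ raises the degree by at least $|k|-3$ in \eqref{gens}, and hence in $\psi$. So the terms of $\psi$ divisible by $\tau^2$ have degree at least $2|k|-5>|k|+2i$. This proves \eqref{affine}.

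To find the leading term of $F_1$ we rescale. Consider, modulo $\tau^2$,
\[
H^\sigma=\omega\cdot I+I_1I_l+\sigma^{-2}P(\sigma z)+\tau g_k .
\]
For $\sigma\neq0$, the coefficient of $\tau w^kI_1^i$ in its remainder $\psi^\sigma$ is $\sigma^{2i}F_1(\sigma^{-2})$. A term of the normal form of order $\sigma^0$ or $\sigma^1$ involves at most one cubic monomial of $P$ and at most one monomial of $g_k$. It must be invariant under the torus action, so it involves neither. On $\{I_j=0,\ j\notin S\}$ the normal form is therefore
\[
\omega\cdot I+\sigma^2\big(\tfrac12B_SI\cdot I+O(|I|^3)\big),
\]
where the bracket has coefficients polynomial in $\sigma$. It follows that \eqref{gens} and $\psi^\sigma$ have coefficients polynomial in $\sigma$. The remainder of $X_{H^\sigma}(x_l-\psi^\sigma)$ vanishes for $\sigma\ne0$ by invariance, hence also for $\sigma=0$. When $\sigma=\tau=0$ we have $\hat x_l=x_l$, so $\psi^0=\tau\psi'$. The vanishing of the remainder then reads
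\[
(X_{\omega\cdot I}-\omega_l-I_1)\psi'=w^k,\qquad\text{that is}\qquad\psi'=\frac{w^k}{\delta-I_1}.
\]
Thus $\sigma^{2i}F_1(\sigma^{-2})\to\delta^{-i-1}$ as $\sigma\to0$, which proves the claim.

Since $|S|\ge2$, there is a sequence of $k\in\Z^S$ with $|k|\to\infty$ and $\delta\to0$. Take $i=\lfloor|k|/4\rfloor$. For $A\in\N$, the condition that $|\psi_{k,i}|\le A^{|k|}$ along this sequence defines a relatively closed set. It suffices to prove that this set is null for every cube measure. Fix all the coordinates of $P$ except $t$ and $\tau$, the ones along $I_1I_l$ and $g_k$. By P\'olya's inequality, the real points where a monic polynomial of degree $i$ has modulus at most $a^i$ form a set of length at most $4a$. Hence $|F_1(t)|\ge|\delta|^{-i/2}$ outside a set of length $4|\delta|^{1/2}$. For the remaining $t$, the coordinate $\tau$ is confined to an interval of length $2A^{|k|}|\delta|^{i/2}=o(2^{-|k|})$. Both probabilities tend to zero along the sequence.
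\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{The Schr\"odinger equation}

\begin{proof}[Proof of Theorem \ref{main-nls}]
\emph{Step 1: the assumption is typical.} The field $\Q(\omega)$ is countable. So the points of $\R^r$ of transcendence degree at most $r-2$ lie in countably many algebraic sets $A$ of dimension at most $r-2$. Fix $A$ and a compact interval $J\subset(0,1)$. The set of $f$ such that $(a_1,\dots,a_r)\in A$ for some $I\in J$ is closed. For fixed $(f_i)_{i>r}$, the map $(f_1,\dots,f_r)\mapsto(a_1,\dots,a_r)$ is an affine isomorphism depending smoothly on $I$. The exceptional $(f_1,\dots,f_r)$ thus form a smooth image of $A\times J$, which has measure zero.

\emph{Step 2: existence and uniqueness.} The tangent space at $0$ of an invariant manifold $\cM$ is invariant under the linear flow. As the $|\omega_j|$ are distinct and non-zero, it equals some $E_S$, and $\cM$ is a graph over $E_S$. The lowest order term in the difference of two such graphs commutes with the linear flow, so it vanishes by rational independence. Hence $S$ determines $\cM$. In particular, $\cM$ is preserved by gauge transformations and translations. For $j\in S$ the line $E_{\{j\}}$ is the fixed space of a group of these symmetries, so near $0$ it lies in $\cM$.

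If $S$ is a coset, $E_S$ is clearly invariant. Let $S$ be affinely independent. Each $j$ in the coset generated by $S$ can be written uniquely as $j=\sum_{i\in S}n_i(j)\,i$, with integers $n_i(j)=O(\langle j\rangle)$ of sum $1$. We look for solutions $u_j=U_je^{-\im n(j)\cdot\lambda t}$ supported in this coset, with $\lambda\in\R^S$. The equations are
\[
(n(j)\cdot\lambda-\omega_j)U_j=(f(|U|^2)U)_j .
\]
For $\lambda$ near $\omega_S$ and $j\notin S$, the factor on the left is comparable to $\langle j\rangle^2$ in modulus. The implicit function theorem gives these $U_j$ as analytic functions of $(U_S,\lambda)$. For $j\in S$, the symmetries and the conjugation of all Fourier coefficients show that the right hand side is $U_j$ times a real analytic function of $(|U_i|^2)_{i\in S}$ and $\lambda$. This function is real valued and vanishes at $U_S=0$. Dividing by $U_j$, we solve for $\lambda$. This gives the manifolds (ii).

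From now on we suppose that $\cM$ exists, with $S$ neither a coset nor affinely independent, and we seek a contradiction.

\emph{Step 3: expansion at a plane wave.} Choose a finitely supported $\kappa\in\Z^S\setminus\{0\}$ with $\sum\kappa_j=0$ and $\sum\kappa_jj=0$. Choose $j_0$ with $\kappa_{j_0}\ne0$. For small $I>0$ set
\[
u=\sqrt I\,e^{\im j_0\cdot\vartheta-\im(\omega_{j_0}+f(I))t}(1+\psi),
\]
and shift all indices by $j_0$, so that $0\in S$. Let $\varpi$ be the Fourier multiplier $\varpi_j=\omega_{j_0+j}-\omega_{j_0}$. Then
\begin{equation}\label{psi}
\im\psi_t=\varpi\psi+(1+\psi)\sum_{i\ge1}\frac{a_i}{i!}(\psi+\bar\psi+|\psi|^2)^i .
\end{equation}
We diagonalize the linear part by the usual Bogoliubov transformation (see e.g.\ \cite{FGL13}). For $j\ne0$, the numbers $e_j=(\varpi_j+\varpi_{-j})/2=|j|^2+O(1)$ are non-zero, hence bounded away from zero. Put $\chi_j=(1+2a_1/e_j)^{1/4}$, $\xi_0=\psi_0$ and
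\[
\xi_j=\tfrac12\chi_j(\psi_j+\overline{\psi_{-j}})+\tfrac12\chi_j^{-1}(\psi_j-\overline{\psi_{-j}}),\qquad
\Omega_j(a_1)=\tfrac12(\varpi_j-\varpi_{-j})+e_j\chi_j^2 .
\]
The linear equations become $\im\dot\xi_j=\Omega_j\xi_j$ for $j\ne0$, together with a nilpotent block in $(\xi_0,\bar\xi_0)$. Moreover $\Omega_j=\varpi_j+a_1+O(a_1^2)$ uniformly in $j$. For small $I$, the manifold $\cM$ is near $\xi=0$ a translation invariant analytic graph $\xi_l=\phi_l(\xi_S,\bar\xi_S)$, $l\notin S$.

\emph{Step 4: resonant amplitudes.} A \emph{resonance} at $a_1$ is a finitely supported $\nu\in\Z^{S\setminus\{0\}}$ such that
\[
l:=\sum\nu_jj\notin S\qquad\text{and}\qquad\nu\cdot\Omega(a_1)=\Omega_l(a_1).
\]
We claim that the values of $a_1$ admitting a resonance are dense near $0$. Let $\Gamma\ne S$ be the group generated by $S$. Let $l\mapsto\nu^l$ be a homomorphism on $\Gamma$ with $\sum\nu^l_jj=l$. If $\Gamma\setminus S$ is infinite, let $l\to\infty$ in this set and put $\nu'=\nu^l$, $A=|l|^2$. Otherwise $S$ is infinite. Then fix $l\in\Gamma\setminus S$, let $j\to\infty$ in $S$, and put $\nu'=\nu^{l-j}+\mathbf 1_{\{j\}}$, $A=-|j|^2$. In both cases $\Omega_l-\nu'\cdot\Omega=A(1+o(1))$, uniformly in $a_1$.

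Restrict the shifted $\kappa$ to $S\setminus\{0\}$. The function $\kappa\cdot\Omega(a_1)$ is non-zero at $0$ by rational independence, and its derivative there is non-zero by the choice of $j_0$. So on any interval near $0$ the oscillation of $(\Omega_l-\nu'\cdot\Omega)/(\kappa\cdot\Omega)$ tends to infinity. This quotient therefore takes an integer value $q$, and $\nu'+q\kappa$ is a resonance. The claim is proved.

Assumption \ref{ass} implies $f\not\equiv0$. So we can choose an arbitrarily small $I$ such that $a_1=If'(I)$ admits a resonance. Let $\nu$ be one with $r=\sum|\nu_j|$ minimal. We have $r\ge2$, because $\Omega_l+\Omega_{-l}=2e_l\chi_l^2\ne0$. The function $\nu\cdot\Omega-\Omega_l$ is algebraic over $\Q(\omega)$ and does not vanish at $0$. Hence $a_1$ lies in the algebraic closure $\Bbbk\subset\C$ of $\Q(\omega)$, and so do all the $\chi_j$ and $\Omega_j$.

\emph{Step 5: the obstruction.} Let $F$ be the nonlinear part of the vector field in the variables $\xi$, and let $\mathcal L$ be its linear part on $E_S$. If $\xi_S(0)$ is finitely supported, Duhamel's formula shows that $\xi_S(t)$ is differentiable at $t=0$. At such points
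\begin{equation}\label{inv}
(\mathcal L+\im\Omega_l)\phi_l=F_l(\xi_S,\phi)-D\phi_l\,F_S(\xi_S,\phi),\qquad l\notin S.
\end{equation}
By translation invariance, $\phi_l$ and $F_l$ contain only monomials $\xi^\alpha\bar\xi^\beta$ with $\sum(\alpha_j-\beta_j)j=l$. So each Taylor coefficient of the right hand side is a finite sum. On these monomials, $\mathcal L+\im\Omega_l$ acts as $-\im((\alpha-\beta)\cdot\Omega-\Omega_l)$, with $\Omega_0=0$, plus a nilpotent operator preserving the degree in $(\xi_0,\bar\xi_0)$. By minimality of $r$, it is invertible in all degrees below $r$. Thus $\phi$ has no linear part and, by induction, its coefficients of degree less than $r$ lie in the field $\Bbbk'=\Bbbk(a_2,\dots,a_{r-1})$.

Now take $l=\sum\nu_jj$ and the coefficient of $\xi^{\nu^+}\bar\xi^{\nu^-}$ in \eqref{inv}. On the left it is zero. On the right all contributions lie in $\Bbbk'$, except that of the term $a_r(\psi+\bar\psi)^r/r!$ in \eqref{psi}. This term is a real function, so it enters $F_l$ through $-\im\chi_l^{-1}$ times its $l$-th Fourier coefficient. We have
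\[
\psi+\bar\psi=\xi_0+\bar\xi_0+\sum_{j\ne0}\chi_j^{-1}\big(\xi_je^{\im j\cdot\vartheta}+\bar\xi_je^{-\im j\cdot\vartheta}\big),
\]
so its contribution is $a_r$ times a non-zero element of $\Bbbk$. Hence $a_r\in\Bbbk'$. Since also $a_1\in\Bbbk$, the numbers $a_1,\dots,a_r$ have transcendence degree at most $r-2$. This contradicts Assumption \ref{ass}.
\end{proof}

\appendix
\section{Construction of adapted charts and proof of the homological estimates}

\subsection{Proof of Proposition \ref{exist}}
Let $V$ be the twisting germ. In this proof $(x,y)$ are Birkhoff coordinates and $z$ are the original ones. Constants may depend on $P$, on $V$ and on the truncation order $N$ used below.

\emph{Step 1: coordinates along $V$.} Since $V$ is twisting, $S\ne\emptyset$. We relabel the indices, and we replace some pairs $(x_j,y_j)$ by $(y_j,-x_j)$, which changes the sign of $\omega_j$. In this way we may assume that $T=\{1,\dots,d\}$, that $x_1,\dots,x_d\notin\hat\fp$, that $1\in S$, and that
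\[
t_1:=\Omega_2/\Omega_1-\omega_2/\omega_1\notin\fz .
\]
Setting $I_l=0$ for $l>d$, we regard $\fz$ and $t_1$ in $\C[[I_1,\dots,I_d]]$. There $\fz$ has height $d-m$, with $m\ge1$. Choose $f_1,\dots,f_{d-m}$ and $\Delta_0$ as in (F2). By Lemma \ref{ideal}, once $\Delta_0x_1\cdots x_d$ is inverted, $\hat\fp$ is generated by the $c=2n-d-m$ series
\begin{equation}\label{vhat}
f_1(I),\dots,f_{d-m}(I),\qquad x_l,\ y_l\quad(l>d).
\end{equation}
Their differentials are independent modulo $\hat\fp$. So $\dim V=d+m$, and $c\ge1$.

We observe that if $t(0)=0$ and $dt$ is a linear combination of the $df_i$ modulo $\fz$, then $t\in\fz$. Otherwise (F3) would give an arc annihilating $\fz$, but neither $t$ nor the denominators of the combination. Along this arc $t$ would be constant, hence zero, which is absurd. By this observation $dt_1$ is independent of the $df_i$. We can therefore choose $t_2,\dots,t_m$ among the $I_j$ so that $J=\det\partial(t,f)/\partial I\notin\fz$.

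When $d=n$ we also need the series
\[
\kappa_j=\partial_jf_1-(\Omega_j/\Omega_1)\,\partial_1f_1,\qquad 2\le j\le n .
\]
After reordering the $f_i$, some $\kappa_j$ is not in $\fz$. Indeed, otherwise all the $df_i$ are proportional to $dh$ modulo $\fz$. Then $c=1$, and $h\in\fz$ by the observation. Since $\{H=0\}$ is irreducible, this gives $V=\{H=0\}$, which is excluded. Let $j_0$ be the least index with $\kappa_{j_0}\notin\fz$.

Let $\Delta=\Delta_0Jt_1I_1$, multiplied by $\kappa_{j_0}$ if $d=n$. By (F3) there is an arc $\gamma$ annihilating $\fz$ such that $\Delta\circ\gamma$ has finite order $o$. After a change of parameter, $\gamma=O(s^2)$ and $t_1\circ\gamma=s^q$ for some $q$. We set $p=2o+2$.

\emph{Step 2: the formal chart.} Denote the series \eqref{vhat} by $\hat v_1,\dots,\hat v_c$, ordered so that $\hat v_1=x_n$ if $d<n$ and $\hat v_1=f_1$ if $d=n$. We introduce $(\zeta,w,v)$ by
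\begin{equation}\label{chart}
t(I)=t(\gamma(s))+s^p\zeta,\qquad x_j=sw_j\quad(j\le d),\qquad \hat v=s^pv .
\end{equation}
To solve for $I=(I_1,\dots,I_d)$, let $v'$ be the part of $v$ corresponding to $f$, and put $I=\gamma+s^{o+1}\iota$. Let $A=\partial(t,f)/\partial I$ evaluated at $\gamma$. The matrix $s^oA^{-1}$ has no pole, and the equations become
\[
\iota=s^oA^{-1}\big((s\zeta,sv')-sR(s,\iota)\big),\qquad R=O(|\iota|^2).
\]
They have a unique solution $\iota$, a power series in $(s,s\zeta,sv')$ without constant term. At this $I$, each factor of $\Delta$ is a unit times a power of $s$ with exponent at most $o$. In particular $\Delta_0(I)\ne0$, so $I$ annihilates $\fz$ when $v=0$.

Set $y_j=I_j/(sw_j)$ for $j\le d$, and go back to the original coordinates. We obtain
\[
z=\hat\Xi\in(s\cA[[s]])^{2n},\qquad \cA=\C[\zeta,w^{\pm1},v].
\]
The Jacobian of $(\zeta,v')\mapsto I$ is $s^{pd}/J(I)$. Hence $\det D\hat\Xi$ is $s^{o_1}$ times a unit of $\cA[[s]]$, for some $o_1$. We complete the type with $b=\max(5pn^2,2o_1+2)$. By \eqref{bnf}, the field $\hat\Xi^*X_H$ is
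\begin{equation}\label{model}
\dot\zeta=0,\qquad \dot w_j=\Omega_jw_j,\qquad \dot v'=0,\qquad \dot v_a=\pm\Omega_lv_a\ \text{ if }\hat v_a\in\{x_l,y_l\}.
\end{equation}

\emph{Step 3: the chart, and {\rm(A1)}, {\rm(A2)}.} Truncate $\hat\Xi$ in $s$, set $s=\rho$, and round the coefficients to $\rho^\ell\Z[\im]$. Let the truncation order tend to infinity slowly enough as $\rho\to0$. Then the resulting maps $\Xi$ have exponents bounded by $\ell$, and admit $\hat\Xi$ as their asymptotic expansion, uniformly on compact sets. Asymptotic expansions are compatible with derivatives, with composition by convergent series and with inversion of units. So $D\Xi^{-1}=O(\rho^{-o_1})$, and $\Xi$ is a chart. Moreover, the pull-backs by $\Xi$ of $X_H$ and of the Poisson tensor have the formal pull-backs as their expansions.

From now on $N$ is large in terms of $M$ and of the type. Truncating a series means dropping its terms of order at least $N$ in $s$ and setting $s=\rho$. At $v=0$, each $\Omega_j$ equals $\omega_j$ plus $s$ times a series in $(s,s\zeta)$. Its truncation is therefore $\omega_j+O(\rho)$ for $|\zeta|\le1/\rho$. We define $\lambda_j$ for $j\ne2$, and the $\Lambda_a$, by truncating the coefficients of \eqref{model} at $v=0$. By \eqref{chart}, at $v=0$ we have
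\[
\Omega_2=(\omega_2/\omega_1+s^q+s^p\zeta_1)\,\Omega_1 .
\]
So we take $\mu=\omega_2/\omega_1+\rho^q$, which is real, and $\lambda_2=(\mu+\rho^p\zeta_1)\lambda_1$. Then (A1) holds, and (A2) holds with an error $O(\rho^N)$.

\emph{Step 4: the invariant graph.} Since $\hat v_a\in\hat\fp$, there are $F_a\in\fp$ with $F_a-\hat v_a=O(|z|^N)$. Then $\rho^{-p}F\circ\Xi=v+O(\rho^{N-p})$ on compact sets. So in the interior of $U_2\times\{|v|\le1\}$ the zero set of $F\circ\Xi$ is a graph $v=\phi(\xi)$, with $|\phi|\le\eps$. In this domain, $\Xi^{-1}(V)$ is an analytic subset of the graph, of pure dimension $d+m$. The graph is connected and has the same dimension. Hence the two coincide as soon as $\Xi^{-1}(V)$ is not empty.

Let $\mathbf p$ be the point $\zeta=0$, $w=(1,\dots,1)$, $v=0$. The arc $\hat\Xi(\mathbf p)$ annihilates $\hat\fp$. By (F4), $V$ has a point at distance $O(\rho^N)$ from $\Xi(\mathbf p)$. By the inverse function theorem, the image of the domain contains the ball of radius $\rho^{2o_1+2}$ about $\Xi(\mathbf p)$. So $\Xi^{-1}(V)$ is the whole graph, which is therefore invariant. Thus $P\in\cG(\Xi)$.

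\emph{Step 5: {\rm(A3)}.} Formulas \eqref{chart} express $\zeta,w,v$ as series in $(s,z)$ divided by a power of $s$. Moreover $w_1^{-1}=sy_1/I_1$, and $1/I_1\in\C[\zeta,v]((s))$. Cut these series at a high enough order and set $s=\rho$. We obtain polynomials in $z$, of bounded degree and of norm $\rho^{-O(1)}$, whose compositions with $\Xi$ are $\zeta_i$, $w_j$, $w_1^{-1}$, $v_a$ up to $O(\rho^N)$ in the $C^1$ norm on compact sets. The polynomial representing $w_2$ vanishes at $z=0$.

For $k\in\cR$, only $k_1$ can be negative. Substituting these polynomials in $\zeta^\beta w^k$ thus gives a polynomial. If $d=n$ we call it $g_{k\beta}$. If $d<n$, we multiply it by the polynomial representing $\rho^py_n$ to get $g_{k\beta}$. There are $O(K)$ factors. So the degree is $O(K)\le K/\sqrt\rho$ and the norm is $\rho^{-O(K)}\le\eta^{-1/10}$. The order at the origin is at least $k_2\ge3$.

On $U\times\{|v|\le\frac12\}$ each factor has modulus at most $1+O(\rho^N)$. The gradient of $g_{k\beta}\circ\Xi$ is thus $O(K)$, and it differs from that of the corresponding monomial by $O(K^2\rho^N)$. The Poisson tensor is $O(\rho^{-2o_1})$ in the chart. Hence $|W|\le K^2$, and $W^{v_1}$ is given by the formal computation, with an error less than $\eps$.

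If $d<n$, that computation is $\dot v_1=s^{-p}\partial_{y_n}(s^py_n\zeta^\beta w^k)=\zeta^\beta w^k$, and we take $\theta_k=1$. If $d=n$, we have $\dot I_j=-k_j\zeta^\beta w^k$. We then take for $\theta_k$ the truncation at $v=0$ of
\[
-s^{-p}\,k\cdot\nabla f_1=-s^{-p}\Big(\frac{\partial_1f_1}{\Omega_1}\,k\cdot\Omega+\sum_{j\ge2}k_j\kappa_j\Big).
\]
In this case $\Lambda_1=0$, so at a zero of $\delta_{k,1}$ the first term in the bracket is $O(K\rho^N)$. The $\kappa_j$ with $j<j_0$ vanish at $v=0$. The term $\kappa_{j_0}$ is bounded below by a constant times $\rho^o$. For $j>j_0$ we have $k_j\le2\rho^{2p}k_{j_0}$. Since $k_{j_0}\ge1$ and $o<p$, we conclude that $|\theta_k|\ge1$ at these zeros. \qed

\subsection{Proof of Lemma \ref{homo}}
(i) Let $(k,a)$ be a good mode of $\cE$, and write $\delta=\delta_{k,a}$, $\varphi=u_{k,a}$. Let $\zeta^0$ be a point where $|\varphi|$ attains its maximum on the unit polydisc, and let $\tau=1/(4mQ)$. The polydisc of radius $\tau$ centered at $(1-\tau)\zeta^0$ is contained in the unit one. On it, Bernstein's inequality gives $|\varphi|\ge\frac12|\varphi(\zeta^0)|$.

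Let $\mathsf m(R)$ be the maximum of $|\delta|$ on the concentric polydisc of radius $R$. We have $\mathsf m(2)\ge1$ because the mode is good, and $\mathsf m(1/(2\rho))\le K^2$ by (A1). By Hadamard's three circles theorem,
\[
\frac{\log\mathsf m(2)-\log\mathsf m(\tau)}{\log(2/\tau)}\le\frac{\log K^2}{\log(1/(4\rho))}\le3b .
\]
Therefore $\mathsf m(\tau)\ge(\tau/2)^{3b}$, and $\sup|\varphi|\le K^C\sup|\delta\varphi|\le K^C|L_0u|_0$, the suprema being taken on the unit polydisc. We sum over the modes, whose number is at most $K^C$, and apply Bernstein's inequality to $Du$.

(ii) For $k\in\cR$ we have $\delta_{k,1}/\lambda_1=k_2\rho^p\zeta_1+O(K\rho^{2p})$ with $k_2\ge K$. Rouch\'e's theorem gives the zero.

(iii) Let $(k,a)$ and $(k',a)$ be bad modes with $k_j=k_j'$ for $j\ge3$. By (A1),
\[
|k_1-k_1'+(k_2-k_2')(\mu+\rho^p\zeta_1)|\le2C_0\qquad\text{for all }|\zeta_1|\le1 .
\]
So $|k_2-k_2'|\le2C_0\rho^{-p}$, and $k_2'$ determines $k_1'$ up to a bounded error. There are thus at most $C\rho^{-p}Q^{d-2}$ bad modes, and
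\[
\dim\cE_{\rm b}\le C\rho^{-p}Q^{d+m-2}\le C\rho^{-p-2n}K^{d+m-2}.
\]
On the other hand $\#\cR\ge K^d\rho^{pn^2}$, so $r\ge\rho^{pn^2}K^{d+m-1}$. The claim follows because $K=\rho^{-b}$ with $b>pn^2+p+2n$. \qed

\end{document}
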